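\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{conv}[thrm]{Convention}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\kk}{\mathfrak k}
\newcommand{\cc}{\mathfrak c}
\newcommand{\vv}{\mathfrak v}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ad}{Ad}

\title[Continuation of conformal maps]{Sub-Riemannian conformal invariants and the continuation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that a germ of a conformal map between real analytic equiregular sub-Riemannian manifolds of dimension at least three continues along every path, provided the target is compact and is not locally conformal to a Carnot group. This extends the Pinchuk--Vitushkin theorem of CR geometry to Riemannian conformal geometry, to quaternionic contact geometry, and to distributions of any step whose symbol may vary from point to point. The main step is the construction of scalar conformal invariants which do not vanish at the zeros of the conformal curvature.
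\end{abstract}

\maketitle

\section{Introduction}

It is a classical fact that a local isometry from a real analytic Riemannian manifold to a complete one continues along every path, see \cite[Ch.~VI]{KN}. For conformal maps the statement is false, even if the target is compact. For example, the covering $\R^n\to\R^n/\mathbb Z^n$ composed with an inversion does not continue to the centre of the inversion. In CR geometry, where the subject goes back to Poincar\'e and Alexander \cite{Al}, flat targets are the only obstruction. By the theorem of Pinchuk \cite{Pi} and Vitushkin, Ezhov and Kruzhilin \cite{VEK}, a local equivalence between compact, non-spherical, strictly pseudoconvex real analytic hypersurfaces continues along every path. Spherical counterexamples were given in \cite{BS}.

A \emph{sub-Riemannian manifold} $(M,H,g)$ is a manifold with a bracket generating distribution $H$ and a metric $g$ on $H$. It is \emph{equiregular} if for each $i$ the brackets of length at most $i$ of sections of $H$ span a subbundle $H^i$ of $TM$. A smooth diffeomorphism $\phi$ between open subsets of two such manifolds is \emph{conformal} if $\phi_*H=H'$ and $\phi^*g'=\lambda^2g$ for a positive function $\lambda$. We call $M$ \emph{flat} if every point has a neighbourhood conformal to an open subset of a Carnot group with a left invariant metric.

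Riemannian manifolds, strictly pseudoconvex CR manifolds with the Levi metric, and the quaternionic contact (qc) manifolds of Biquard \cite{Biq} are all equiregular. In these examples the nilpotent approximation, or \emph{symbol}, is the same at every point. For a general equiregular manifold, already for a general metric on a contact distribution in dimension five, it varies.

We ask whether the continuation theorem is special to CR geometry, and show that it is not. In the next two theorems $M$ and $M'$ are connected, real analytic, equiregular sub-Riemannian manifolds of dimension at least three.

\begin{thrm}\label{main1}
If $M'$ is compact and not flat, then every germ of a conformal diffeomorphism from $M$ to $M'$ is real analytic and continues, as such a germ, along every path in $M$.
\end{thrm}

This follows from a uniform estimate. Balls refer to an auxiliary Riemannian distance on $M$.

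\begin{thrm}\label{main2}
Let $M'$ be compact and not flat, and let $K\subset M$ be compact. There are $r>0$ and $L\ge1$ such that every germ at a point $x\in K$ of a conformal diffeomorphism to $M'$ extends to a real analytic conformal embedding $\phi:B(x,r)\to M'$ with $L^{-1}g\le\phi^*g'\le Lg$.
\end{thrm}

Flatness is decided by the Weyl tensor for Riemannian manifolds (the Cotton tensor in dimension three). For qc manifolds it is decided by the qc conformal curvature $W^{qc}$ of Ivanov and Vassilev \cite[Theorem~1.2]{IV}. We thus obtain

\begin{cor}\label{main3}
Let $M$ and $M'$ be compact, connected, real analytic, equiregular sub-Riemannian manifolds of dimension at least three which are not flat. For instance, they may be Riemannian with Weyl (Cotton) tensor not identically zero, or qc with $W^{qc}\not\equiv0$. Then every conformal diffeomorphism between connected open subsets of $M$ and $M'$ induces a conformal diffeomorphism of the universal covers. If both manifolds are simply connected, it extends to a conformal diffeomorphism $M\to M'$.
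\end{cor}

In the last section we determine the compact flat targets for which continuation holds, which completes the answer.

Several related results are known. Infinitesimal automorphisms of analytic rigid structures continue along all paths \cite{Am,Gr}. Degenerating sequences of conformal maps defined on a fixed domain force flatness, see \cite{F1} for rank one parabolic geometries and \cite{F2} for local conformal maps. In Theorem~\ref{main2} neither the domain nor the derivative of the germ is controlled in advance. Where the conformal curvature does not vanish, its norm singles out a metric, and the problem reduces to one about isometries. This classical device is used in \cite{W} for CR and in \cite{IV} for qc manifolds. We know of no earlier proof of Theorem~\ref{main1} across the zeros of the curvature outside the CR case, nor of one for variable symbols.

Our proof finds a canonical metric at the zeros as well. From a density $f$ which vanishes to finite order at a point we build an invariant quadratic expression in the derivatives of $f$ which is non-zero there. The construction uses the semiholonomic Verma modules of Eastwood and Slov\'ak \cite{ES} and the curved Casimir operator of \v Cap and Sou\v cek \cite{CSo}. The expressions are curved relatives of the conformal Rankin--Cohen brackets of \cite{OR}. They do not vanish because an enveloping algebra has no zero divisors. Unlike the invariants of \cite{FG}, they need no ambient metric. To treat variable symbols we adapt the normalization procedures of Tanaka and Morimoto, see \cite{CS,Mo}.

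\begin{rmrk}
The theorems fail for indefinite metrics, as the manifolds of Frances \cite{F3} show. The metric
\[
2dx_1dx_2+2dx_3dx_4+x_3^2dx_1^2+\textstyle\sum_{j>4}dx_j^2
\]
on $\R^n$ is Ricci flat and not flat, hence not conformally flat. The map which multiplies $x_1,x_3$ by $\frac12$, $x_2,x_4$ by $\frac18$, and the other coordinates by $\frac14$ is a homothety. The quotient of $\R^n\setminus\{0\}$ by this map is compact, and the projection does not continue to the origin.
\end{rmrk}

\textbf{Organization of the paper.} Section~\ref{s:review} recalls the symbol and its prolongation. Section~\ref{s:conn} constructs the canonical connections, and Section~\ref{s:inv} the non-vanishing invariants. The main theorems are proved in Section~\ref{s:proof}. Section~\ref{s:flat} treats flat targets.

\begin{conv}
\begin{enumerate}[a)]
\item From now on $M$ and $M'$ are connected, real analytic, equiregular and of dimension at least three. Analytic means real analytic.
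\item A construction is \emph{natural} if it commutes with all smooth conformal diffeomorphisms between open sets on which it is defined.
\item A subscript on a tensor denotes its homogeneous component of that degree.
\end{enumerate}
\end{conv}

\section{Sub-Riemannian manifolds}\label{s:review}

\subsection{The symbol}
The symbol at $x$ is the graded nilpotent Lie algebra $\m_x=\bigoplus_{i=1}^s\m_{x,-i}$, $\m_{x,-i}=H^i_x/H^{i-1}_x$, together with the inner product on $\m_{x,-1}$. The iterated bracket $H^{\otimes i}_x\to\m_{x,-i}$ is onto and induces an inner product $g_i$ on $\m_{x,-i}$. Replacing $g$ by $\lambda^2g$ multiplies $g_i$ by $\lambda^{2i}$.

Fix a graded Euclidean space $\vv=\bigoplus\vv_{-i}$ with the same dimensions, and let $E$ act on $\vv_{-i}$ by $-i$. The degree of a tensor over $\vv$ is its eigenvalue under $E$. Put
\[
O=\textstyle\prod_iO(\vv_{-i}),\qquad C=O\times\exp\R E,
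\]
and let $\cc$ be the Lie algebra of $C$. The graded maps $b:\vv\to\m_x$ which are isometries for some metric $g_b$ in the conformal class form a principal $C$-bundle $\mathcal F\to M$. We have $g_{b\exp tE}=e^{2t}g_b$. Pulling back the bracket gives an analytic equivariant map
\[
\mu:\mathcal F\to\Lambda=\Hom(\Lambda^2\vv,\vv)_0 .
\]
Two symbols are isomorphic exactly when the values of $\mu$ lie in the same $O$-orbit. Invariant polynomials separate the orbits of a compact group. Hence, \emph{if the symbol is constant on an open set, it is constant on $M$}.

\subsection{Iwasawa symbols}
For a symbol $\m$ let $G_0=K_0\times\exp\R E$ be the group of its graded automorphisms which are conformal on $\m_{-1}$. The group $K_0$ is compact. Let $\g_0=\kk_0\oplus\R E$ be the Lie algebra of $G_0$. The Tanaka prolongation $\g=\m\oplus\g_0\oplus\g_1\oplus\cdots$ is defined inductively: for $\ell\ge1$, $\g_\ell$ consists of the maps $Z:\m\to\bigoplus_{i<\ell}\g_i$ of degree $\ell$ with
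\begin{equation}\label{prol}
Z[X,Y]=[ZX,Y]+[X,ZY].
\end{equation}

\begin{thrm}[\cite{CO}]\label{CO}
Let $\dim\m\ge3$. Either $\g_1=0$, or $\g$ is a simple Lie algebra of real rank one, graded by its restricted roots.
\end{thrm}

In the second case we call $\m$ an \emph{Iwasawa symbol} and put
\[
\n=\g_1\oplus\g_2,\qquad\p=\g_0\oplus\n,\qquad P=G_0\ltimes\exp\n,\qquad Q=\textstyle\sum_i i\dim\g_i\ \ (i>0).
\]
We scale the Killing form $(\cdot,\cdot)$ so that $(E,E)=1$. It is negative definite on $\kk_0$, makes $\kk_0$ orthogonal to $E$, and puts $\m$ and $\n$ in duality.

On $C^j=\Hom(\Lambda^j\m,\g)\cong\Hom(\Lambda^j(\g/\p),\g)$ we have the Lie algebra differential $\partial$ and Kostant's codifferential $\partial^*$. Both preserve degrees, and $\partial^*$ is $P$-equivariant. By Kostant's Hodge decomposition \cite[Section~3.3.1]{CS}, $\partial^*\partial$ is an automorphism of $\im\partial^*$. By \eqref{prol}, $H^1(\m,\g)$ vanishes in positive degrees. So the same decomposition gives
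\begin{equation}\label{hodge}
C^1_\ell=\partial\g_\ell\oplus(\im\partial^*\cap C^1_\ell),\qquad\ell\ge1 .
\end{equation}

\subsection{Densities}
A \emph{density of weight $w$} assigns to each metric $g$ in the conformal class a function $f_g$, with $f_{\lambda^2g}=\lambda^{-w}f_g$. Equivalently, it is an $O$-invariant function on $\mathcal F$ with $f(b\exp tE)=e^{-wt}f(b)$. The squared norm of a tensor of degree $j$ is a density of weight $2j$. A positive density $I$ of weight $d>0$ determines the metric
\begin{equation}\label{natmet}
g^I=I_g^{2/d}\,g,
\end{equation}
which does not depend on $g$.

Let $I_1,\dots,I_p$ be non-negative analytic densities of positive integer weights $d_i$, and let $d$ be a common multiple of the $d_i$. We call $\sum I_i^{d/d_i}$ their \emph{homogeneous sum}. It is an analytic density, positive wherever one of the $I_i$ is.

\section{Torsion, curvature and the normal connections}\label{s:conn}

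\subsection{Weyl structures}
A \emph{Weyl structure} consists of a splitting $TM\cong\bigoplus H^i/H^{i-1}$ of the filtration and a principal connection on $\mathcal F$. Together they give a linear connection $\nabla$ on $TM$, with torsion $T$ and curvature $R$. Since $[H^i,H^j]\subset H^{i+j}$, the torsion has only components of degree $\ge0$, and $T_0=-\mu$. Put
\[
\mathcal K=(T-T_0,\ R,\ \nabla\mu).
\]
All components of $\mathcal K$ have positive degree.

\begin{prop}\label{weyl}
\begin{enumerate}[a)]
\item The set of points with non-Iwasawa symbol is open and carries a natural analytic Weyl structure. An open subset of it is flat if and only if $\mathcal K=0$ there.
\item Every analytic metric in the conformal class extends to an analytic Riemannian metric, in such a way that sub-Riemannian isometries are isometries of the extensions.
\end{enumerate}
\end{prop}

\begin{proof}
A Weyl structure is described by a $\vv$-valued solder form $\theta$ and a $\cc$-valued connection form $\gamma$ on $\mathcal F$. Any other one has the form
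\[
\theta'=\theta+a\theta,\qquad\gamma'=\gamma+A\theta,
\]
where $\varphi=(a,A)$ is an equivariant function with values in the positive degree part of $\Hom(\vv,\vv\oplus\cc)$.

Suppose that $\varphi$ has only components of degree $\ge\ell$. Substitute in $T'=d\theta'+\gamma'\wedge\theta'$ and $R'=d\gamma'+\gamma'\wedge\gamma'$. The derivatives of $\varphi$ and the terms quadratic in $\varphi$ contribute only in degrees $>\ell$. So $T$, $R$ and $\nabla\mu$ do not change in degrees $<\ell$, and
\begin{equation}\label{change}
\begin{aligned}
(T'-T)_\ell(X,Y)&=A_\ell(X)Y-A_\ell(Y)X-a_\ell\mu(X,Y)+\mu(a_\ell X,Y)+\mu(X,a_\ell Y),\\
(R'-R)_\ell(X,Y)&=-A_\ell\,\mu(X,Y).
\end{aligned}
\end{equation}
For $\ell=1$ and $X\in\vv_{-1}$ we also have $\nabla'_X\mu-\nabla_X\mu=A_1(X)\cdot\mu$. Let $\mathcal N_1=(T_1,(\nabla\mu)_1)$, and $\mathcal N_\ell=(T_\ell,R_\ell)$ for $2\le\ell\le s$. Then
\[
\mathcal N'_\ell=\mathcal N_\ell+\delta_\ell\varphi_\ell,
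\]
where $\delta_\ell$ is a linear map depending analytically on $\mu$.

For $\ell\ge2$ the map $\delta_\ell$ is injective. Indeed, let $\delta_\ell\varphi_\ell=0$. The map $A_\ell$ is defined on $\vv_{-\ell}$, which is spanned by brackets, so $A_\ell=0$ by the second line of \eqref{change}. By the first line $a_\ell$ is then a derivation. It vanishes on $\vv_{-1}$ for reasons of degree, hence everywhere.

For $\ell=1$ the equation $A_1(X)\cdot\mu=0$ says that $A_1(X)\in\g_0$, and the first line of \eqref{change} becomes \eqref{prol}. Thus $\ker\delta_1=\g_1$. In particular, being non-Iwasawa is an open condition.

Where $\g_1=0$, we impose the conditions $\mathcal N_\ell\perp\im\delta_\ell$ successively for $\ell=1,\dots,s$. They do not depend on the metric in the class, since $\mathcal N_\ell$ is homogeneous. Starting from any local analytic Weyl structure, each step has a unique solution $\varphi_\ell$, which is analytic, and later steps do not disturb earlier ones. Two Weyl structures satisfying all the conditions coincide, as one sees from the lowest component of their difference. This gives a natural Weyl structure.

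The left invariant Weyl structure of a Carnot group has $\mathcal K=0$, so it is the natural one. Conversely, let $\mathcal K=0$. Then there are local parallel frames in $\mathcal F$. The vector fields of such a frame have the constant structure tensor $\mu$, and so identify $M$ locally and conformally with a Carnot group. This proves a).

For b), repeat the construction with the orthonormal frames of the given metric and with $O$ in place of $C$. The kernel of $\delta_1$ is now $\{Z\in\g_1:[Z,\m_{-1}]\subset\kk_0\}$. It is zero at every point, because for an Iwasawa symbol
\[
([Z,X],E)=(Z,[X,E])=(Z,X),\qquad X\in\m_{-1}.
\]
So the metric determines a splitting, and we transfer $\bigoplus g_i$ to $TM$ by means of it.
\end{proof}

\subsection{The Cartan connection near an Iwasawa symbol}
Fix an Iwasawa symbol $\m=(\vv,\mu_0)$. The stabilizer of $\mu_0$ in $C$ is $G_0$. Let $h(x)$ be the squared distance from $\mu(b)$, $b\in\mathcal F_x$, to the compact orbit $O\mu_0\subset\Lambda$, and let
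\[
M_\varepsilon=\{h<\varepsilon\}.
\]
The number $\varepsilon>0$ will be chosen small, depending only on $\m$. By the tubular neighbourhood theorem, $h$ is analytic on $M_\varepsilon$. Also, the frames $b$ for which $\mu_0$ is the point of $O\mu_0$ nearest to $\mu(b)$ form an analytic $G_0$-subbundle $\mathcal F_0\subset\mathcal F$ over $M_\varepsilon$.

Note that $C^2_0=\Lambda$ and that $C^1_0$ is the space of graded endomorphisms of $\m$. The derivative at $u=0$ of $u\mapsto(\exp u)^*\mu_0$ is $\partial$. By the implicit function theorem, for $b\in\mathcal F_0$ there is a unique small $u(b)\in\im\partial^*\cap C^1_0$ such that
\begin{equation}\label{tau}
\tau(b):=\mu_0-(\exp u(b))^*\mu(b)\quad\text{satisfies}\quad\partial^*\tau(b)=0 .
\end{equation}
The functions $u$ and $\tau$ are analytic and $G_0$-equivariant. They vanish over the points with symbol $\m$, and they are uniformly small with $\varepsilon$.

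Let $B=\mathcal F_0\times_{G_0}P$. We call a Cartan connection $\omega:TB\to\g$ \emph{adapted} if it induces the filtration $H^i$ on the base and, at each $b\in\mathcal F_0\subset B$, the graded frame $b\circ\exp u(b)$. Analytic adapted connections exist locally, as one sees in a trivialization.

For $\xi\in\g$ let $\hat\xi=\omega^{-1}(\xi)$. The curvature $\kappa:B\to C^2$ is given by
\begin{equation}\label{struct}
[\hat\xi,\hat\eta]=\widehat{[\xi,\eta]}-\widehat{\kappa(\xi,\eta)},
\end{equation}
and $\kappa(\xi,\cdot)=0$ for $\xi\in\p$. For an adapted connection $\kappa$ has only components of degree $\ge0$, and $\kappa_0=\tau$. We call $\omega$ \emph{normal} if $\partial^*\kappa=0$.

When $\tau\equiv0$ the next statement is Tanaka's theorem. We follow the proof in \cite[Section~3.1]{CS} and keep track of $\tau$.

\begin{prop}\label{cartan}
If $\varepsilon$ is small enough, analytic normal adapted connections exist locally on $M_\varepsilon$. Any two smooth normal adapted connections over the same open set are related by an automorphism of $B$ which induces the identity on $B/\exp\n=\mathcal F_0$.
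\end{prop}

\begin{proof}
Two adapted connections are related by $\omega'=\omega+\varphi\circ\omega$, where $\varphi:B\to C^1$ is equivariant and of positive degree. Let $\varphi$ have only components of degree $\ge\ell$. As in \eqref{change}, $\kappa'$ and $\kappa$ agree in degrees $<\ell$, and
\begin{equation}\label{change2}
\kappa'_\ell=\kappa_\ell+\partial\varphi_\ell+\tau*\varphi_\ell,
\end{equation}
where $(\tau*\varphi)(X,Y)=\varphi\tau(X,Y)-\tau(\varphi X,Y)-\tau(X,\varphi Y)$. Choose $\varepsilon$ so small that
\[
D_\ell=\partial^*(\partial+\tau*)
\]
is an automorphism of $\im\partial^*\cap C^1_\ell$ for each of the finitely many relevant $\ell\ge1$.

By \eqref{tau}, $\partial^*\kappa$ vanishes in degree zero. Suppose that it vanishes in degrees $<\ell$. Then $\partial^*\kappa_\ell$ is invariant under $\exp\n$. Define $\varphi=-D_\ell^{-1}\partial^*\kappa_\ell$ on $\mathcal F_0$ and extend it equivariantly to $B$. By \eqref{change2} the new connection is normal up to degree $\ell$. Existence follows by induction.

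Now let $\omega$ and $\omega'$ be normal, and let their difference $\varphi$ begin in degree $\ell$. By \eqref{hodge}, on $\mathcal F_0$ we can write $\varphi_\ell=\partial Z+\psi$ with $Z\in\g_\ell$ and $\psi\in\im\partial^*$. Extend $Z$ equivariantly to $B$, and pull back $\omega'$ by the automorphism $b\mapsto b\exp(-Z(b))$. The result is again normal and adapted. Its difference from $\omega$ begins with $\psi$, since $\Ad(\exp Z)X=X-\partial Z(X)+\cdots$. Then \eqref{change2} gives $D_\ell\psi=0$, so $\psi=0$. After finitely many such steps the two connections agree.
\end{proof}

We regard densities on $M_\varepsilon$ as functions on $B$ which are invariant under $K_0\exp\n$ and satisfy $\hat Ef=-wf$. By Proposition~\ref{cartan}, a density computed from $\omega$ by a universal formula is independent of the choice of the normal connection. It is therefore natural and analytic.

\begin{lemma}\label{flat}
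If a non-empty open subset of $M$ is flat, then $M$ is flat. If the symbol is constant and Iwasawa, then flatness is equivalent to $\kappa\equiv0$.
\end{lemma}

\begin{proof}
Let the symbol be constant and Iwasawa, so that $M_\varepsilon=M$ and $u=0$. The Maurer--Cartan form of a Carnot group defines an adapted connection with $\kappa=0$. Hence flatness implies $\kappa\equiv0$. Conversely, if $\kappa\equiv0$, the fields $\hat X$, $X\in\m$, span a copy of $\m$. Their integral manifolds project locally diffeomorphically to $M$ and give conformal charts in the Carnot group.

If an open subset of $M$ is flat, the symbol is constant on a smaller open set, hence on $M$. One of the analytic objects $\mathcal K$ and $\kappa$ is then defined over all of $M$. It vanishes on an open set, so it vanishes everywhere.
\end{proof}

\section{Conformal invariants at the zeros of a density}\label{s:inv}

We keep the notation of the preceding subsection.

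\begin{thrm}\label{inv}
Let $w\ge Q/2$. To every density $f$ of weight $w$ on an open subset of $M_\varepsilon$ one can associate densities $J_m(f)\ge0$ of weight $4(w+m)$, $m=0,1,2,\dots$, with the following properties.
\begin{enumerate}[a)]
\item The map $f\mapsto J_m(f)$ is natural and preserves analyticity.
\item If the symbol at $x$ is $\m$ and the Taylor series of $f$ at $x$ is not zero, then $J_m(f)(x)>0$ for some $m$.
\end{enumerate}
\end{thrm}

\subsection{The semiholonomic module}
Let $\widetilde U$ be the quotient of the tensor algebra of $\g$ by the relations
\[
Z\xi-\xi Z=[Z,\xi],\qquad Z\in\p,\ \xi\in\g .
\]
By \eqref{struct} it acts on functions on $B$ through $\xi\mapsto\hat\xi$. Let $\widetilde V$ be the quotient of $\widetilde U$ by the left ideal generated by $\n$, $\kk_0$ and $E+w$, and let $v$ be the class of $1$. For $z\in\widetilde V$ the function $zf$ on $B$ is well defined. The same quotient of the enveloping algebra $U(\g)$ is the generalized Verma module $V=U(\m)v$. Let $q:\widetilde V\to V$ be the projection.

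Moving the letters from $\p$ to the right, we see that $\widetilde V$ is spanned by words in $\m$ applied to $v$. Hence
\[
\widetilde V=\textstyle\bigoplus_{\ell\ge0}\widetilde V_\ell,\qquad \widetilde V_0=\R v,
\]
where $\widetilde V_\ell$ is finite dimensional and $E$ acts on it by $-(w+\ell)$. We call $\ell$ the \emph{level}. Elements of $\g_i$ lower the level by $i$. The group $K_0$ acts on each $\widetilde V_\ell$, and $(zf)(bk)=((kz)f)(b)$ for $k\in K_0$.

The Casimir tensor of $(\cdot,\cdot)$ defines an element $\mathcal C\in\widetilde U$ which commutes with $\p$ and $K_0$. Let $X_a$ and $Z_a$ be dual homogeneous bases of $\m$ and $\n$, and let $T_r$ be a basis of $\kk_0$ with $(T_r,T_t)=-\delta_{rt}$. The pairing of $\sum[Z_a,X_a]$ with an element of $\g_0$ is the trace of that element on $\n$. So this sum equals $QE$, and
\begin{equation}\label{cas}
\mathcal C=E^2+QE-\sum_rT_r^2+2\sum_aX_aZ_a .
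\end{equation}
In particular, $\mathcal C$ acts on $V$ by the scalar $\beta=w(w-Q)$.

Let $W_\ell\subset\widetilde V_\ell$ be the generalized eigenspace of $\mathcal C$ for the eigenvalue $\beta$. The sum of the $W_\ell$ is stable under $\p$ and $K_0$, and $q(W_\ell)=V_\ell$. Define a $K_0$-invariant pairing of $W_\ell$ with the part $U(\n)_\ell$ of degree $\ell$ of $U(\n)$ by
\[
Fz=\langle z,F\rangle\,v,\qquad z\in W_\ell,\ F\in U(\n)_\ell .
\]

\begin{lemma}\label{pair}
This pairing is non-degenerate for every $\ell$.
\end{lemma}

\begin{proof}
Let $\ell>0$. By \eqref{cas}, $\mathcal C$ acts on the vectors of $W_\ell$ annihilated by $\n$ as
\[
(w+\ell)(w+\ell-Q)-\textstyle\sum T_r^2 .
\]
Since $K_0$ is compact, $-\sum T_r^2$ is diagonalizable with non-negative eigenvalues. Moreover,
\[
(w+\ell)(w+\ell-Q)-\beta=\ell(2w+\ell-Q)>0 .
\]
Hence $\n$ annihilates no non-zero vector of $W_\ell$.

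Suppose that $z\in W_\ell$ pairs to zero with $U(\n)_\ell$. For $Z\in\g_i$, $i>0$, we have $\langle Zz,F\rangle=\langle z,FZ\rangle=0$ for all $F$. By induction on the level, $Zz=0$, and therefore $z=0$. Thus $W_\ell$ injects into the dual of $U(\n)_\ell$. On the other hand, $\dim W_\ell\ge\dim V_\ell=\dim U(\n)_\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{inv}}
By Lemma~\ref{pair} there are unique functions $\Phi_\ell:B\to U(\n)_\ell$ with
\[
(zf)(b)=\langle z,\Phi_\ell(b)\rangle\qquad\text{for all }z\in W_\ell .
\]
They are $K_0$-equivariant and satisfy $\hat E\Phi_\ell=-(w+\ell)\Phi_\ell$. We set $\Phi_\ell=0$ for $\ell<0$. For $Z\in\g_i$, $i>0$, we have
\[
\langle z,\hat Z\Phi_\ell\rangle=(Zz)f=\langle Zz,\Phi_{\ell-i}\rangle=\langle z,\Phi_{\ell-i}Z\rangle .
\]
In terms of the formal series $\Phi=\sum\Phi_\ell$, this says that $\hat Z\Phi=\Phi Z$.

Let $\sigma$ be the anti-automorphism of $U(\n)$ with $\sigma(Z)=-Z$ on $\n$, and put
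\[
\Psi=\Phi\,\sigma(\Phi),\qquad\Psi_\ell=\sum_{i+j=\ell}\Phi_i\,\sigma(\Phi_j).
\]
Then
\[
\hat Z\Psi=\Phi Z\,\sigma(\Phi)+\Phi\,\sigma(\Phi Z)=0 .
\]
So $\Psi_\ell$ is invariant under $\exp\n$, is $K_0$-equivariant, and satisfies $\hat E\Psi_\ell=-(2w+\ell)\Psi_\ell$. Using a fixed $K_0$-invariant inner product on $U(\n)_{2m}$, we define
\[
J_m(f)=|\Psi_{2m}|^2 .
\]
This is a density of weight $4(w+m)$. Part a) follows from Proposition~\ref{cartan}.

To prove b), fix $b\in B$ over $x$. The fields $\hat\xi$ span $TB$, so $(zf)(b)\ne0$ for some $z\in\widetilde V$. Let $m$ be the least level at which this happens. We claim that
\begin{equation}\label{kerq}
(zf)(b)=0\qquad\text{for all }z\in\widetilde V_m\cap\ker q .
\end{equation}
By the Poincar\'e--Birkhoff--Witt theorem, such a $z$ is a sum of elements
\[
S\,(XY-YX-[X,Y])\,S'v
\]
of level $m$, where $X,Y\in\m$ are homogeneous and $S,S'$ are words in homogeneous elements of $\m$. Let $\xi_a$ be a homogeneous basis of $\g$. By \eqref{struct}, this element sends $f$ to
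\[
-\sum_a\hat S\bigl(\kappa^a(X,Y)\,\hat\xi_a\hat S'f\bigr).
\]
Expand by the Leibniz rule. Since $\kappa$ has no components of negative degree, every term contains a derivative of $f$ of level at most $m$. The level equals $m$ only if the coefficient is an undifferentiated component of $\kappa_0=\tau$. These coefficients vanish at $b$, because the symbol at $x$ is $\m$. The derivatives of lower level vanish at $b$ by the choice of $m$. This proves \eqref{kerq}.

Since $\widetilde V_m=W_m+(\widetilde V_m\cap\ker q)$, we conclude that $\Phi_m(b)\ne0$, while $\Phi_\ell(b)=0$ for $\ell<m$. Therefore
\[
\Psi_{2m}(b)=\Phi_m(b)\,\sigma(\Phi_m(b)).
\]
The right-hand side is not zero, because $U(\n)$ has no zero divisors. \qed

\section{Canonical metrics. Proofs of Theorems~\ref{main1} and~\ref{main2}}\label{s:proof}

We may assume that some non-empty open subset of $M$ is conformal to an open subset of $M'$, since otherwise there is nothing to prove. As $M'$ is not flat, Lemma~\ref{flat} shows that no non-empty open subset of $M$ or of $M'$ is flat. Also, the symbol of $M$ is constant if and only if that of $M'$ is.

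\begin{prop}\label{can}
Let $x\in M$ and $y\in M'$ have isomorphic symbols. Then there are neighbourhoods $U$ of $x$ and $U'$ of $y$, with analytic Riemannian metrics whose restrictions to $H$ and $H'$ lie in the given conformal classes, such that every conformal diffeomorphism between open subsets of $U$ and $U'$ is an isometry.
\end{prop}

It is enough to find a natural analytic density $I$ of positive weight, given by the same rule near $x$ and near $y$, which is positive at both points. Conformal maps then preserve the metric $g^I$ of \eqref{natmet}, and hence its extension from Proposition~\ref{weyl}~b). We construct $I$ in three cases. Let $\m$ be the common symbol.

\subsection{Case 1, $\m$ is not Iwasawa}
Use the natural Weyl structure of Proposition~\ref{weyl}~a). The analytic tensor $\mathcal K$ does not vanish identically near $x$, nor near $y$. So there is a $k$ such that at each of the two points one of $\mathcal K,\nabla\mathcal K,\dots,\nabla^k\mathcal K$ is non-zero. All homogeneous components of these tensors have positive degree. We take for $I$ the homogeneous sum of their squared norms.

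\subsection{Case 2, $\m$ is Iwasawa and the symbol is constant}
By Lemma~\ref{flat}, $\kappa\not\equiv0$, while $\kappa_0\equiv0$. Let $j\ge1$ be the least degree with $\kappa_j\not\equiv0$. By analyticity, $j$ is the same on every open subset of $M$, and hence also on $M'$. The lowest component $\kappa_j$ is invariant under $\exp\n$. So $f_0=|\kappa_j|^2$ is a natural analytic density of weight $2j$, and its Taylor series is non-zero at every point.

Put $f=f_0^{\,Q}$, which has weight at least $Q/2$. By Theorem~\ref{inv} there are $m$ and $m'$ with $J_m(f)(x)>0$ and $J_{m'}(f)(y)>0$. We take for $I$ the homogeneous sum of $J_m(f)$ and $J_{m'}(f)$.

\subsection{Case 3, $\m$ is Iwasawa and the symbol is not constant}
The natural analytic function $h$ vanishes at $x$ and at $y$. It does not vanish identically near either point, for the symbol would then be constant. Since $H$ is bracket generating, $dh|_H$ does not vanish identically near either point. Thus $f_0=\bigl|dh|_H\bigr|^2$ is a natural analytic density of weight $2$ on $M_\varepsilon$ and $M'_\varepsilon$, with non-zero Taylor series at $x$ and $y$. We define $f$ and $I$ from $f_0$ as in Case~2.

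This completes the proof of Proposition~\ref{can}.

\subsection{Proof of Theorem~\ref{main2}}
The set $K\times M'$ is compact. So it suffices to find, for each $(x,y)\in K\times M'$, a neighbourhood $U_0\times U_0'$ and constants $r,L$ which work for all germs sending a point of $U_0$ to a point of $U_0'$.

If the symbols at $x$ and $y$ are not isomorphic, the same is true for all nearby pairs, because the orbit space $\Lambda/O$ is Hausdorff. In this case there are no such germs.

Otherwise take $U$ and $U'$ from Proposition~\ref{can}. Choose smaller neighbourhoods $U_0$, $U_0'$ and $\rho>0$ so that, at all points of $U_0$ and $U_0'$, the exponential maps embed the balls of radius $\rho$ into fixed compact subsets of $U$ and $U'$.

Let $\phi$ be a conformal germ with $\phi(x_1)=y_1$, where $x_1\in U_0$ and $y_1\in U_0'$. It is an isometry, so near $x_1$
\[
\phi=\exp_{y_1}\circ\,d\phi_{x_1}\circ\exp_{x_1}^{-1}.
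\]
The right-hand side is an analytic embedding of the whole geodesic ball of radius $\rho$ about $x_1$. Near the centre it is an isometry and maps $H$ to $H'$. Both properties are analytic identities, so they hold on the whole ball. Hence the extension is conformal.

The extension preserves the metrics $g^I$, and on the fixed compact sets these are uniformly comparable to $g$ and $g'$. This gives $L$. Finally, the geodesic balls of radius $\rho$ about the points of $U_0$ contain auxiliary balls of a fixed radius $r$. \qed

\subsection{Proof of Theorem~\ref{main1}}
Let $c:[0,1]\to M$ be a path starting at the base point of the germ. Apply Theorem~\ref{main2} to $K=c([0,1])$. It shows in particular that the germ is analytic. Choose $0=t_0<\dots<t_N=1$ with $c([t_i,t_{i+1}])\subset B(c(t_i),r)$. Extend the germ at $c(t_i)$ to $B(c(t_i),r)$, and take the germ of the extension at $c(t_{i+1})$. After $N$ steps we reach $c(1)$. \qed

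\subsection{Proof of Corollary~\ref{main3}}
Lift a germ of the given map to the universal covers. By Theorem~\ref{main1} and the monodromy theorem, the lifted germ and its inverse extend to analytic, locally conformal maps $\widetilde M\to\widetilde M'$ and $\widetilde M'\to\widetilde M$. Both compositions are the identity near a point, hence everywhere. If $M$ and $M'$ are simply connected, the resulting diffeomorphism agrees with the given analytic map on its connected domain. \qed

\section{The flat case}\label{s:flat}

For a symbol $\m$ let $\mathbb X$ be the Carnot group with Lie algebra $\m$ if $\m$ is not Iwasawa. If $\m$ is Iwasawa, let $\mathbb X$ be the sphere at infinity of the corresponding rank one symmetric space. In both cases $\mathbb X$ is simply connected. By the Liouville theorem of \cite{CO}, a conformal diffeomorphism between connected open subsets of $\mathbb X$ extends to a conformal automorphism of $\mathbb X$. Hence a flat manifold with symbol $\m$ has a developing map from its universal cover to $\mathbb X$. The manifold is called \emph{complete} if this map is a diffeomorphism.

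\begin{thrm}
For a compact $M'$ the following are equivalent.
\begin{enumerate}[a)]
\item For every $M$, every germ of a conformal diffeomorphism from $M$ to $M'$ continues along every path.
\item Either $M'$ is not flat, or it is flat and complete.
\end{enumerate}
\end{thrm}

\begin{proof}
In view of Theorem~\ref{main1} we may assume that $M'$ is flat. Let $D':\widetilde M'\to\mathbb X$ be its developing map and $\pi:\widetilde M'\to M'$ the projection.

Suppose that $D'$ is a diffeomorphism and that a germ from $M$ to $M'$ is given. By Lemma~\ref{flat}, $M$ is flat. Let $D$ be its developing map. Lifted to $\widetilde M$, the germ has the form $\pi\circ D'^{-1}\circ\alpha\circ D$ for an automorphism $\alpha$ of $\mathbb X$. This expression is defined on all of $\widetilde M$, so the germ continues along every path.

Conversely, assume a) and take $M=\mathbb X$. A local inverse of $D'$ then extends to a local diffeomorphism $F:\mathbb X\to\widetilde M'$ with $D'\circ F=\mathrm{id}$. The image of $F$ is open. It is also closed, since it is the fixed point set of $F\circ D'$. Hence $F$ is onto, and $D'$ is a diffeomorphism.
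\end{proof}

\begin{thebibliography}{VEK}

\bibitem[Al]{Al} H. Alexander, \emph{Holomorphic mappings from the ball and polydisc}, Math. Ann. 209 (1974).

\bibitem[Am]{Am} A. M. Amores, \emph{Vector fields of a finite type $G$-structure}, J. Differential Geom. 14 (1979).

\bibitem[Biq]{Biq} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).

\bibitem[BS]{BS} D. Burns and S. Shnider, \emph{Spherical hypersurfaces in complex manifolds}, Invent. Math. 33 (1976).

\bibitem[CS]{CS} A. \v Cap and J. Slov\'ak, \emph{Parabolic geometries I}, Math. Surveys Monogr. 154, Amer. Math. Soc., 2009.

\bibitem[CSo]{CSo} A. \v Cap and V. Sou\v cek, \emph{Curved Casimir operators and the BGG machinery}, SIGMA 3 (2007).

\bibitem[CO]{CO} M. G. Cowling and A. Ottazzi, \emph{Conformal maps of Carnot groups}, Ann. Acad. Sci. Fenn. Math. 40 (2015).

\bibitem[ES]{ES} M. Eastwood and J. Slov\'ak, \emph{Semiholonomic Verma modules}, J. Algebra 197 (1997).

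\bibitem[FG]{FG} C. Fefferman and C. R. Graham, \emph{The ambient metric}, Ann. of Math. Stud. 178, Princeton Univ. Press, 2012.

\bibitem[F1]{F1} C. Frances, \emph{Sur le groupe d'automorphismes des g\'eom\'etries paraboliques de rang 1}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\bibitem[F2]{F2} C. Frances, \emph{D\'eg\'enerescence locale des transformations conformes pseudo-riemanniennes}, Ann. Inst. Fourier 62 (2012).

\bibitem[F3]{F3} C. Frances, \emph{About pseudo-Riemannian Lichnerowicz conjecture}, Transform. Groups 20 (2015).

\bibitem[Gr]{Gr} M. Gromov, \emph{Rigid transformations groups}, in G\'eom\'etrie diff\'erentielle (Paris, 1986), Hermann, 1988.

\bibitem[IV]{IV} S. Ivanov and D. Vassilev, \emph{Conformal quaternionic contact curvature and the local sphere theorem}, J. Math. Pures Appl. 93 (2010).

\bibitem[KN]{KN} S. Kobayashi and K. Nomizu, \emph{Foundations of differential geometry}, Vol.~I, Interscience, 1963.

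\bibitem[Mo]{Mo} T. Morimoto, \emph{Cartan connection associated with a subriemannian structure}, Differential Geom. Appl. 26 (2008).

\bibitem[OR]{OR} V. Ovsienko and P. Redou, \emph{Generalized transvectants--Rankin--Cohen brackets}, Lett. Math. Phys. 63 (2003).

\bibitem[Pi]{Pi} S. Pinchuk, \emph{On holomorphic mappings of real analytic hypersurfaces}, Math. USSR Sb. 34 (1978).

\bibitem[VEK]{VEK} A. G. Vitushkin, V. V. Ezhov and N. G. Kruzhilin, \emph{Continuation of holomorphic mappings along real-analytic hypersurfaces}, Trudy Mat. Inst. Steklov. 167 (1985).

\bibitem[W]{W} S. M. Webster, \emph{On the transformation group of a real hypersurface}, Trans. Amer. Math. Soc. 231 (1977).

\end{thebibliography}

\end{document}
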